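\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\w}{\mathsf w}
\newcommand{\e}{\mathbf e}
\newcommand{\B}{\mathsf B}
\newcommand{\dd}{\mathrm d}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\N}{\mathcal N}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title[Restriction for Lorentzian paraboloids]{The restriction conjecture for Lorentzian paraboloids and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Fourier restriction conjecture, in every dimension, for the paraboloid of a nondegenerate quadratic form with exactly one negative eigenvalue. With the recently settled elliptic case, this covers all paraboloids in $\R^4$. As applications we obtain local smoothing for the corresponding non-elliptic Schr\"odinger equations, up to the endpoint regularity, and the Bochner--Riesz conjecture for these paraboloids and for one-sheeted hyperboloids of revolution.
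\end{abstract}
\maketitle

\section{Introduction}
Let $n\ge3$, $d=n-1$, and let $Q$ be a nondegenerate quadratic form on $\R^d$. The extension operator
\[
Ef(x,t):=\int_{|\xi|\le1}e^{2\pi i(x\cdot\xi+tQ(\xi))}f(\xi)\,d\xi
\]
is the model case of a H\"ormander type operator with the straight condition of Gao, Li and Wang \cite{GLW}. They conjectured that all such operators are bounded on $L^p$ for $p>\frac{2n}{n-1}$, whatever the signature. For $E$ this is Stein's conjecture \cite{St}.

\begin{conjecture}\label{coj}
For $p>\frac{2n}{n-1}$ one has $\|Ef\|_{L^p(\R^n)}\lesssim\|f\|_{L^p}$.
\end{conjecture}

The estimates of \cite{GLW} concern convex phases. For definite $Q$, after much work including \cite{BG,GHI,WW}, the conjecture now follows from OpenAI's local smoothing theorem for the wave equation; see \cite{XW} for an exposition.

\begin{theorem}[\cite{OAI}]
Conjecture \ref{coj} holds if $Q$ is definite.
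\end{theorem}

If $Q$ is indefinite, the paraboloid contains lines. A wave with frequencies near one of them can stay for a time $R$ in a slab of thickness one, far below the width $R^{1/2}$ of a wave packet. Transverse equidistribution and $\ell^2$ decoupling then fail, and the Gaussian filter used in \cite{OAI} grows in the negative directions. Lee \cite{Lee} and Vargas \cite{V} proved bilinear estimates in this setting. For $n=3$, Demeter and Wu \cite{DW} reached $p>22/7$, and Guo, Liu and Xi \cite{GLX} extended this to all negatively curved surfaces.

Call $Q$ \emph{Lorentzian} if $Q$ or $-Q$ has exactly one negative eigenvalue. For such forms the theorem of Hickman and Iliopoulou, which is sharp among H\"ormander type operators of this signature, reads as follows. See \cite{BHR} for recent refinements.

\begin{theorem}[\cite{HI}]
For Lorentzian $Q$, the estimate in Conjecture \ref{coj} holds for $p>2\frac{3n-1}{3n-5}$ if $n$ is odd, and for $p>2\frac{3n}{3n-4}$ if $n$ is even.
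\end{theorem}

Our main result is the full range.

\begin{theorem}\label{main}
Let $n\ge3$ and let $Q$ be Lorentzian. Then
\[
\|Ef\|_{L^p(\R^n)}\lesssim\|f\|_{L^p}\qquad\text{for all }p>\frac{2n}{n-1}.
\]
\end{theorem}

Every nondegenerate form on $\R^3$ is definite or Lorentzian, so Conjecture \ref{coj} is settled for $n=4$. We do not treat forms with at least two eigenvalues of each sign, or non-quadratic phases. Thus the conjecture of \cite{GLW} is not proved here in full.

Following a proposal of Stein \cite{St}, we deduce Theorem \ref{main} from a weighted $L^2$ estimate. The weights are built from quaternionic plurisubharmonic functions, with two extra real variables for each coordinate. That idea is due to \cite{OAI}, although we use no theorem from that paper. The weighted estimate is proved by contradiction. We follow the wave from short to long time scales along a random chain of Lorentz boosted wave packets, using lossless steps whenever they are available. A power loss produces a stationary chain in which they are often unavailable. An entropy argument shows that the weight is then flat in the directions in which the velocities spread, and this provides a lossless step after all. The entropy argument adapts the high entropy method of Einsiedler and Katok \cite{EK}, and is related to the magnification methods of \cite{HS,Wu}. Caps adapted to null directions appear in \cite{Lee,V,GMO,DW}. For $d\ge3$ there is a continuum of null directions, and the packets must be pruned to make them almost orthogonal.

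Section \ref{app} contains the applications and Section \ref{red} the reduction to the weighted estimate. Sections \ref{wav} and \ref{cha} introduce wave packets and chains. Flatness is proved in Section \ref{fla}, and the case $d=2$ in Section \ref{pla}. Section \ref{pru} treats pruning, and Section \ref{fin} completes the proof.

{\bf Notations.} We write $X\lesssim Y$ for $X\le CY$. Constants may depend on $d$, on $\ep$ and on the constant $A_0$ in Definition \ref{wt}, but never on $R$ or on the functions. In an exponent $C\ep$ or $C\delta$, the constant depends only on $d$. The unit ball is $\B$. A \emph{body} is a compact convex set $P$ with nonempty interior and a center of symmetry. Its dilate about the center is $\lambda P$, and its translate to the origin is $P^\circ$. Shannon entropy and mutual information are $\mathbf H$ and $\mathbf I$.

\section{Applications}\label{app}
Throughout this section $Q$ is Lorentzian and $\chi\in C_c^\infty(\R^d)$.

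\subsection{Local smoothing for non-elliptic Schr\"odinger equations}
\begin{corollary}
If $p\ge2+\frac2d$ is finite and $s>2d(\frac12-\frac1p)-\frac2p$, then
\[
\|e^{itQ(D)}f\|_{L^p(\R^d\times[1,2])}\lesssim\|f\|_{L^p_s(\R^d)}.
\]
\end{corollary}
\begin{proof}
We argue as in \cite{Ro,GLW}. At frequency $\lambda$ the kernel decays rapidly for $|x|\gg\lambda$, so we may localize $f$ to a ball of radius $\lambda$. By the explicit formula for the propagator, $|e^{itQ(D)}f(x)|$ is then comparable to $\lambda^d|E[f(\lambda\cdot)]|$, evaluated at a fixed linear image of $(\lambda x/t,\lambda^2/t)$. Theorem \ref{main} and H\"older's inequality give the bound $\lambda^{d-(2d+2)/p+\ep}\|f\|_p$. Sum over dyadic $\lambda$.
\end{proof}

\subsection{Multiplier problem}
Put $\alpha_k(p)=\max\{k|\frac12-\frac1p|-\frac12,0\}$.
\begin{corollary}
Let $1\le p\le\infty$. The multiplier $(\xi_n-Q(\xi'))_+^\alpha\chi(\xi')$, smoothly cut off in $\xi_n$, is bounded on $L^p(\R^n)$ for $\alpha>\alpha_n(p)$. The multiplier $(Q(\xi)-1)_+^\alpha\chi(\xi)$ is bounded on $L^p(\R^d)$ for $\alpha>\alpha_d(p)$.
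\end{corollary}
\begin{proof}
For the first claim, compare \cite{Ca}. Rescaling the preceding proof gives
\[
\|\chi(D)e^{itQ(D)}f\|_{L^p(\R^d\times[-R,R])}\lesssim R^{d(1/2-1/p)+\ep}\|f\|_p,\qquad p=\tfrac{2n}{n-1}.
\]
By Minkowski's inequality in the last variable, a piece of the multiplier of thickness $R^{-1}$ has norm $O(R^{\ep-\alpha})$ on this $L^p$.

For the second claim, decompose the multiplier into pieces $R^{-\alpha}\eta_R(R(Q-1))\chi$ with $\hat\eta_R$ uniformly bounded and supported in $[-1,1]$. Apart from the factor $R^{-\alpha}$, such a piece $T_R$ is an average of $\chi(D)e^{itQ(D)}$ over $|t|\lesssim R$. We may localize $f$ to $R\B$. Apply Proposition \ref{exist} in $\R^d$, and Theorem \ref{weighted} to the resulting time-independent weight. We get $\int_X|T_Rf|^2\lesssim R^\ep|X|^{1/d}\|f\|^2_{2d/(d-1)}$ for unions $X\subset CR\B$ of unit cubes. Hence $T_R$ has norm $O(R^\ep)$ on $L^{2d/(d-1)}$. In both cases, summation, interpolation and duality finish the proof.
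\end{proof}

\section{Reductions}\label{red}
Let $V=\R\times\R^{d-2}\times\R$, with points $x=(x_1,x',x_2)$ and the form $\langle x,x\rangle=2x_1x_2+|x'|^2$. Orthogonal complements refer to this form. After a linear change of variables, $Ef$ is a \emph{solution}, by which we mean a function
\[
u(t,x)=\int_Ve^{2\pi i(\langle x,v\rangle-t\langle v,v\rangle/2)}f(v)\,dv,\qquad f\in L^2.
\]
Thus frequency and velocity coincide. From now on $\rho(D)$ multiplies $f$ by $\rho(v)$. The $L^2(V)$ product $(u_1,u_2)$ of two solutions does not depend on $t$.

\begin{definition}\label{wt}
A \emph{weight} is a positive function $\w$ on the bodies of $\R^n$ such that, for some $A_0$:
\begin{itemize}
\item[W1)] $\w(P')\le\w(P)$ if $P\subset P'$;
\item[W2)] $\w(P)\le A_0\lambda\,\w(\lambda P)$ for $\lambda\ge1$;
\item[W3)] if $P_a\subset P$ are finitely many bodies with $P_a^\circ\supset\eta P^\circ$, then
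\[
\frac1{|P|}\int_P\max_a\w(P_a)1_{P_a}\le A_0\log^{A_0}(2/\eta)\,\w(P).
\]
\end{itemize}
\end{definition}
The truncation $\w_\mu=\min(\mu,\w)$ is a weight with the same $A_0\ge1$ up to a harmless enlargement. So is $P'\mapsto\w(P'\times P'')$ for fixed $P''$.

\begin{theorem}\label{weighted}
Let $R\ge2$. Let $\w$ be a weight on $\R\times V$ with $\w(P)\le\min(1,R^2/D(P))$, where $D(P)$ is the diameter of the projection of $P$ to $V$. Let $w$ be a continuous function with $w\ge\w(P)$ on every body $P$. For $\rho\in C_c^\infty(V)$, $\ep>0$, $t_0\in[0,R]$ and every solution $u$,
\[
\sum_\Delta\w(\Delta)\int_\Delta|\rho(D)u|^2\lesssim_\rho R^{1+\ep}\int_V|u(t_0,x)|^2\big(w(t_0,x)+R^{-1}\big)\,dx,
\]
where $\Delta$ ranges over the unit lattice cubes in $[0,R]\times V$.
\end{theorem}

\begin{proposition}\label{exist}
Let $X\subset R\B\subset\R^n$ be a nonempty union of unit lattice cubes. There are a weight $\w\le\min(1,CR/\operatorname{diam}P)$, with $A_0=A_0(n)$, and a continuous $w\le1$ with $w\ge\w(P)$ on every $P$, such that $\w(\Delta)=1$ for the cubes of $X$ and
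\[
\int_{R\B}w^n\lesssim(\log R)^{n+1}|X|.
\]
The pullback of $\w$ under a linear projection is also a weight.
\end{proposition}
\begin{proof}
A function on $\mathbb H^n$ is plurisubharmonic (psh) if it is upper semicontinuous and subharmonic on right quaternionic lines. We use the following facts on a ball $\Omega$; see \cite{Al,WZ,WK}. A bounded psh function $\varphi$ has a Monge--Amp\`ere measure $\mathrm{MA}(\varphi)\ge0$, equal to $c\prod\Delta\varphi_a$ if $\varphi=\sum\varphi_a(q_a)$ is smooth. If $\liminf_{\partial\Omega}(\varphi-\psi)\ge0$, then
\begin{equation}\label{comp}
\int_{\{\varphi<\psi\}}\mathrm{MA}(\psi)\le\int_{\{\varphi<\psi\}}\mathrm{MA}(\varphi).
\end{equation}
The regularized relative extremal function of a compact $S\subset\Omega$ is psh, takes values in $[-1,0]$, equals $-1$ in the interior of $S$, tends to $0$ at $\partial\Omega$, and has Monge--Amp\`ere measure supported on $S$.

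Write points as $Z+\mathbf kY$, where $Z=z+\mathbf iz'+\mathbf jz''\in\R^{3n}$. Let $\psi$ be the extremal function of $S=\{\operatorname{dist}(Z,X)\le10n,\ |Y|\le r\}$ in a very large ball. For each cube center $z_0$, apply \eqref{comp} with $\varphi=|Z-z_0|^2+|Y|^2/r^2-C$. Summing gives $\int\mathrm{MA}(\psi)\lesssim r^n|X|$. Next let
\[
\varphi=-\frac c{\log R}\sum_{a=1}^n\int_{-2R}^{2R}(1+|Z_a-s|^2)^{-1/2}\,ds .
\]
This function is psh, with values in $[-1,0]$, and $\mathrm{MA}(\varphi)\gtrsim(\log R)^{-n}$ on $S'=\{\operatorname{dist}(Z,R\B)\le1\}$. Comparing $\psi$ with $\lambda\varphi$ gives
\[
\lambda^n|S'\cap\{\psi<-\lambda\}|\lesssim(\log R)^nr^n|X|.
\]
Convolve $-\psi$ with a smooth probability density adapted to $\{|Z|\le1,|Y|\le r/2\}$. As $r\to\infty$, a subsequence converges locally uniformly to a function $G(Z)$. The function $-G$ is psh, $G=1$ within distance $9n$ of $X$, and $\int_{R\B}G(z)^ndz\lesssim(\log R)^{n+1}|X|$.

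On a quaternionic line, $Z$ is an affine function whose linear part $M$ satisfies $3\|M\|^2\le\operatorname{tr}M^{\mathsf t}M$. Hence $-|Z|^{-1}$ is psh, and its Laplacian at $Z$ along the line in direction $Z$ vanishes. Replace $G$ by $\min(G,CR/|Z|)$. Put $w=G|_{\R^n}$, and let $\w(P)$ be the infimum of $G$ over $P\times P^\circ\times P^\circ$.

W1 is clear. For the other properties, make $P$ comparable to the unit cube by a real affine map. If $G\ge\mu$ for $|Z|\le1$, then $G-\mu|Z|^{-1-\eta}$ has no negative minimum on $|Z|\ge1$, because at each point it is strictly superharmonic along the line in direction $Z$. This gives W2. For a superharmonic $G_0\ge0$ on $\R^3$, the Riesz representation shows that the mean of $G_0$ over a cylinder of length one and radius $\eta$ is at most $C\log(2/\eta)$ times its value at any point at bounded distance. Applying this in each $Z_a$ gives W3. These arguments also apply to a pullback of $G$.
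\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{weighted}]
Let $p=\frac{2n}{n-1}$. By $\ep$-removal \cite{Tao,Kim}, it suffices to prove $\|Ef\|_{L^p(r\B)}\lesssim r^\ep\|f\|_p$. Let $u$ be the solution whose initial data are those of $Ef$, smoothly cut off to $Cr\B$. For suitable $\rho$ we have $Ef=\rho(D)u+O(r^{-100n}\|f\|_p)$ on $r\B$. Let $R=r^2$. For $t_0\in[R/2,R]$ the explicit formula for the propagator gives $\|u(t_0)\|_p^2\lesssim R^{-d/n}\|f\|_p^2$, and $u(t_0)$ is negligible outside $CR\B$.

Given a union $X\subset2r\B$ of unit cubes, apply Proposition \ref{exist} with radius $CR$. Choose $t_0$ with $\int_{CR\B}w(t_0,\cdot)^n\lesssim R^{\ep-1}|X|$. Theorem \ref{weighted}, translated in time, and H\"older's inequality give
\[
\int_X|\rho(D)u|^2\lesssim R^{2\ep}|X|^{1/n}\|f\|_p^2 .
\]
Since $(p/2)'=n$, dyadic summation and Bernstein's inequality conclude the proof.
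\end{proof}

\section{Wave packet decomposition}\label{wav}
Assume $R=4^N$. Fix a small $\ep$, put $\delta=c_d\ep^2$ with $c_d$ small, and let $L$ be a power of two. We take $L=2$ when $d=2$, which we call the planar case. Put
\[
\e=(0,0,1),\quad N_\theta=(1,\theta,-\tfrac12|\theta|^2),\quad
g_{\theta,\Lambda}x=\Lambda x_1N_\theta+(0,x',-\theta\cdot x')+\Lambda^{-1}x_2\e .
\]
The vectors $\e,N_\theta$ are null, and $g_{\theta,\Lambda}$ is an isometry of $V$.

A \emph{frame} is a pair $F=(I,\omega)$. Here $I\subset[0,R]$ is a $4$-adic interval with $|I|\ge1$ and left endpoint $t_I$, and $\omega\subset\R^{d-2}$ is an $L$-adic cube of side $1/\Lambda$ and center $\theta$. In the planar case $\omega$ is just the number $\Lambda$. We call $\Lambda$ the \emph{boost} and $\log_4|I|$ the \emph{level}, and put $g=g_{\theta,\Lambda}$. Ancestors are denoted by $I^{(m)}$ and $\omega^{(i)}$, and $F^{(i)}=(I,\omega^{(i)})$. The coordinates of $F$ are $((t-t_I)/|I|,\,|I|^{-1/2}g^{-1}x)$. They preserve the class of solutions.

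Fix a Parseval Gabor frame of $L^2(V)$ whose window has a smooth, compactly supported Fourier transform. In the coordinates of $F$ it gives a Parseval frame of solutions $\phi_T$. These are indexed by \emph{tiles} $T=(F,\ell)$, where $\ell$ runs through a lattice of lines $t\mapsto\ell(t)$, of velocity $v_T$. We also write $T$ for the body
\[
\{(t,\ell(t)+|I|^{1/2}gy):t\in I,\ y\in\B\}.
\]
The frequency support of $\phi_T$, its \emph{cap}, lies in $v_T+C|I|^{-1/2}g\B$. For a subspace $U\subset V$, let $T+\lambda U$ denote $T$ thickened by $U\cap\lambda|I|^{1/2}g\B$.

Let $\dd(T,T')$ be the logarithm of the least $\lambda$ with $T\subset\lambda T'$ and $T'\subset\lambda T$. It satisfies the triangle inequality up to a constant. A ball of radius $r$ contains $O(e^{Cr})$ tiles, and $\w(T)\lesssim e^{\dd(T,T')}\w(T')$. If two frames contain tiles at distance at most $r$, then all their tiles satisfy
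\begin{equation}\label{ad}
|(\phi_T,\phi_{T'})|\le C_Ae^{C_Ar-A\dd(T,T')}\qquad\text{for every }A.
\end{equation}

A \emph{state} is a pair $s=(T,\tau)$ with a threshold $\tau\in2^{\mathbb Z}$, and we add $|\log\tau/\tau'|$ to the distance. In the planar case there are no thresholds. Put $\bar V=V$ in the planar case and $\bar V=V/\R\e$ otherwise. Let $\bar v_s\in\bar V$ be the velocity of $s$, and let $\|\cdot\|_s$ be the norm on $\bar V$ whose unit ball is the image of $|I|^{-1/2}g\B$. The pair $(s,s')$ is \emph{admissible} if
\[
I_s\subsetneq I_{s'},\qquad\|\cdot\|_{s'}\ge2\|\cdot\|_s,\qquad\|\bar v_{s'}-\bar v_s\|_s\le(2+\dd(s,s'))^{C_0},
\]
where $C_0$ is a large constant.

For $r\ge1$ we partition the states into \emph{$r$-clusters}. States of one cluster have the same level, boost and threshold. They have the same ancestors of $I$ and $\omega$ at relative size about $e^{Cr}$. Their lines lie in one cube of a grid of side $e^{Cr}$, in the coordinates of this ancestor frame. A cluster has diameter $O(r)$, and a ball of radius $r$ meets $O(r^3)$ clusters.

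{\bf Transporting energy.} Let $\mu,\nu\ge0$ be functions on sets of states or tiles. We write $\mu\prec\nu$ if there is a Markov kernel $\mathcal P$ with
\[
\sum_a\mu(a)\mathcal P(a,b)e^{\delta\dd(a,b)}\le\nu(b)\qquad\text{for all }b.
\]
Such relations can be added, and composed at the cost of a constant. If $\mu\prec\lambda\nu$, we call $\lambda$ the \emph{price}. The transport is admissible if $\mathcal P$ is supported on admissible pairs.

\begin{lemma}\label{hall}
Let $\mathcal K$ be a matrix of norm at most one on $\ell^2$. Let $\varrho(a,b)\ge1$ have finite sublevel sets in $b$, and let the row and column sums of $|\mathcal K|\varrho$ be at most $X\ge1$. For $c\in\ell^2$ and $0\le\alpha\le\frac12$ there is a Markov kernel, supported in the support of $\mathcal K$, with
\[
\sum_a|(\mathcal Kc)_a|^2\mathcal P(a,b)\varrho(a,b)^\alpha\lesssim X^{2\alpha}|c_b|^2 .
\]
\end{lemma}
\begin{proof}
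Split $\mathcal K=\mathcal K_1+\mathcal K_2$ according to whether $\varrho\le X^2$. The row and column sums of $|\mathcal K_2|\varrho^\alpha$ are at most one, so Cauchy--Schwarz handles $\mathcal K_2$. Also $\|\mathcal K_1\|\le2$. Hence, for every set $S$, the sum $\sum_S|(\mathcal K_1c)_a|^2$ is at most $4\sum|c_b|^2$ taken over the neighbors of $S$. Apply the weighted form of Hall's marriage theorem.
\end{proof}

\begin{lemma}\label{step}
Let $K=4^m$. For tiles $T$ of $(J,\omega)$ and $T'$ of $(J^{(m)},\omega)$, let $\sigma\ge1$ be least with $T'\subset\sigma KT$. For every fixed $q$ and every solution $f$ there is a Markov kernel, supported on pairs with intersecting caps, such that
\[
\sum_T|(f,\phi_T)|^2\mathcal P(T,T')\sigma^qe^{2\delta\dd(T,T')}\lesssim_qK^\ep|(f,\phi_{T'})|^2 .
\]
Moreover $\w(T)\lesssim\sigma K\w(T')$.
\end{lemma}
\begin{proof}
We have $|(\phi_T,\phi_{T'})|\lesssim_A\sigma^{-A}$ and $e^{\dd}\lesssim(\sigma K)^C$. Apply Lemma \ref{hall} with $\varrho=\sigma^A$, $X=C_AK^C$ and $\alpha=(q+1)/A$, for large $A$. The last claim is W1 and W2.
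\end{proof}

\section{Chains of wave packets}\label{cha}
This section and the next will be used twice, for $d=2$ and for $d\ge3$. Suppose that the states carry an energy $\E\ge0$ with the properties below. All transports are admissible, and the constants do not depend on $R$. States of level greater than $N-m_0$ are \emph{terminal}, and nothing is required of them.
\begin{itemize}
\item[M1)] $\E\prec C_1\E$, by a kernel which raises the level by $m_0$.
\item[M2)] There is a set $\G$ of states with $\E1_\G\prec\frac18\E$.
\item[M3)] For $s\notin\G$ and $m\ge m_1$, one frame over $I_s^{(m)}$ is specified, if this interval exists. We let $\N_m(s)$ be the set of $s'$ in that frame, with the threshold of $s$, such that $(s,s')$ is admissible, $\dd(s,s')\le C_1m$ and $\E(s')\ge e^{-C_1m}\E(s)$.
\item[M4)] For $m\ge m_1$ there is a family of \emph{$m$-data}, with which states outside $\G$ may be \emph{compatible}. If one datum is assigned to each $C_1m$-cluster, and $\mathcal S$ is the set of states compatible with the datum of their cluster, then $\E1_{\mathcal S}\prec m^{-5}\E$.
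\end{itemize}
Here $m_1$ is large. Let $\E_{\rm bot}$ be the total energy of some finite set of states of level zero, and $\E_{\rm top}$ that of all terminal states. In both applications we shall prove
\begin{equation}\label{goal}
\E_{\rm bot}\lesssim R^\ep\E_{\rm top}.
\end{equation}
For bounded $R$ this follows from M1. We assume that it fails along a sequence of examples with $R\to\infty$.

\subsection{The stationary chain}
We construct a Markov chain, level by level. Let $p(s)$ be the probability of visiting $s$, starting with $p=\E/\E_{\rm bot}$. At the cost of doubling the prices, all kernels have finite rows.

On arrival at a level, the chain is first \emph{shuffled}. It passes from $s$ to another state $s'$ over the same interval with probability $ce^{-\dd(s,s')^2}\min(1,p(s')/p(s))$, where $c$ is small. This preserves $p$. Then it makes a \emph{move}.

States in $\G$ use M2. Next, for $m=m_1,m_1+1,\dots$, we do the following $m^2$ times. In each $C_1m$-cluster we choose a datum compatible with the largest $p$-mass of remaining states, and these states use M4. The states which are left are called \emph{default} states. By construction,
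\begin{equation}\label{greedy}
\begin{gathered}\text{the default states of a cluster compatible with one $m$-datum}\\
\text{carry at most a fraction $m^{-2}$ of its mass.}\end{gathered}
\end{equation}
For a default state $s$, choose a set $\N'_m(s)$ of at most $d+1$ elements of $\N_m(s)$ whose velocities in $\bar V$ span a simplex of maximal dimension and volume. From $s$ the chain jumps to each element of $\N_m'(s)$ with probability $cm^{-3}$, for every $m\ge m_1$. Otherwise it uses M1.

Put $\lambda=1$ for moves from non-default states, $\lambda=8C_1$ for M1, and $\lambda=e^{C\dd}$ for jumps, with $C$ large. The kernel of the moves satisfies $\sum_s\E(s)\mathcal P(s,s')e^{\delta\dd}/\lambda\le\E(s')$. Since $\log x\le x-1$,
\[
\sum_{s,s'}p(s)\mathcal P(s,s')\log\frac{\E(s)e^{\delta\dd}p(s')}{\lambda\,p(s)\E(s')}\le0 .
\]
The terms $\log(\E/p)$ telescope. By Jensen's inequality at the terminal states,
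\[
\log\frac{\E_{\rm bot}}{\E_{\rm top}}+\delta\,\EE\sum_{\rm moves}\dd\le C\,\EE\,\#\{\text{default moves}\}.
\]
So the expected number of default moves is $\gtrsim N$, and the expected total distance is $O(N)$.

Normalize $p$ to a probability measure on all states, and take an ultraproduct with its Loeb measure. Balls and clusters are finite, and the bound on the distance prevents loss of mass in the kernels. The first and last steps have measure zero. We obtain a stationary Markov chain $(s_k)_{k\in\mathbb Z}$, each step being a move followed by a shuffle, with
\[
\EE\,\dd(s_0,s_1)<\infty,\qquad\PP(s_0\text{ is a default state})>0 .
\]
Given its cluster, $s_0$ is distributed in proportion to $p$. Geometric objects are described in the coordinates of any tile at finite distance from $s_0$, by taking standard parts. We write $T_k,I_k,g_k,\theta_k,\Lambda_k,\ell_k$ for the data of $s_k$. The intervals $I_k$ increase with $k$.

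\subsection{Invariants}
An \emph{invariant} is a measurable object attached to a state, such as a time or an affine subspace, which is almost surely the same for $s_0$ and $s_1$. Two states over the same interval, at finite distance and of comparable mass, can be reached from one state, because of the shuffle. So they have the same invariants.

\begin{lemma}\label{excl}
Suppose that at most two $m$-data are attached to each value of an invariant. The probability that $s_0$ is a default state and is compatible with a datum attached to its invariant tends to zero as $m\to\infty$.
\end{lemma}
\begin{proof}
Let $I^*$ be the ancestor interval of the cluster. The steps have finite mean. So with probability $1-o(1)$ the chain from $s_0$ visits one of the first $m$ ancestors of $I^*$. Hence, outside a set of probability $o(1)$, the invariant takes at most $m$ values on each cluster. Now use \eqref{greedy}.
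\end{proof}

\begin{lemma}\label{zero}
Let $Z$ be a point of an affine space, obtained as a limit along the chain as $k\to+\infty$, or as $k\to-\infty$. There is an invariant affine subspace which contains $Z$, and the law of $Z$ given $s_0$ charges none of its proper affine subspaces. The same holds with linear subspaces.
\end{lemma}
\begin{proof}
Let $f_r(s)$ be the largest conditional probability of an $r$-dimensional subspace. In the direction of the limit, $f_r(s_k)$ is a stationary submartingale, so it is constant. If $f_r(s_0)>0$, martingale convergence gives $f_r(s_k)\to1$ with positive probability. So $f_r\in\{0,1\}$. Take the least $r$ with $f_r=1$.
\end{proof}

Let $D_k$ be the distance of the $k$th shuffle and $\dd_k$ that of the $k$th move. By admissibility the velocities converge in $\bar V$ as $k\to+\infty$, to a limit $\bar{\mathbf v}$. Its distance from the current velocity, in the current norm, is at most
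\[
C\sum_{k\ge0}2^{-k}e^{C(D_0+\dots+D_k)}(2+\dd_k)^{C_0}.
\]
Since $\EE(e^{CD_k}\mid\text{past})\le3/2$, this has a finite moment of some positive order, both before and after a shuffle. Let $\bar{\mathbf v}+\bar U$ be the invariant subspace given by Lemma \ref{zero}. Let $U^+\subset V$ be the preimage of $\bar U$.

\begin{lemma}\label{conf}
The probability that $s_0$ is a default state and some $s'\in\N_m(s_0)$ has velocity at $\|\cdot\|_{s'}$-distance more than $2^{m/4}$ from $\bar{\mathbf v}+\bar U$ tends to zero as $m\to\infty$.
\end{lemma}
\begin{proof}
By the choice of the simplex, some element of $\N_m'(s_0)$ is then at distance $\gtrsim2^{m/4}$. The chain jumps there with probability $cm^{-3}$. By the moment bound, the probability in question is $O(m^32^{-cm})$.
\end{proof}

\section{Flatness property}\label{fla}
Let $\mathbf t=\bigcap_kI_k$. By Lemma \ref{zero}, either $\mathbf t$ is an invariant, or its law given $s_0$ has no atoms. We condition on the invariant event that \emph{$\mathbf t$ has no atoms and $U^+\not\subset\e^\perp$}.

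By the ergodic theorem $\dd(s_k,s_{k+1})=o(|k|)$, and the limit
\[
\gamma=\lim_{|k|\to\infty}\frac{\log(\Lambda_k/\Lambda_0)}{\log(|I_k|/|I_0|)}
\]
exists and is an invariant. Admissibility gives $\gamma<\frac12$, and $|\gamma|<\frac12$ in the planar case. The position of an invariant in the coordinates of $T_k$ is stationary, hence tight. If $\gamma<0$, then $\theta_k$ converges to some $\theta$ as $k\to-\infty$. Let $W$ be the invariant linear span of $N_\theta$ given by Lemma \ref{zero}. We define a subspace $U$ in two cases.

\emph{Case I: $\gamma\ge0$ or $\dim W=1$.} If $\gamma>-\frac12$, the velocities converge in $V$, and $U$ is the direction space of the invariant affine span of their limit. If $\gamma\le-\frac12$, put $U=U^+\cap N_\theta^\perp$.

\emph{Case II: $\gamma<0$ and $\dim W\ge2$.} Put $U=U^+$. Here
\[
\e\in W\subset U .
\]
Indeed, $\Theta=\{\vartheta:N_\vartheta\in U^+\}$ is an affine subspace, and $\Lambda_k\operatorname{dist}(\theta_k,\Theta)$ is tight. As $\Lambda_k\to\infty$ for $k\to-\infty$, we get $\theta\in\Theta$. Next, $W$ contains two null lines, so it is nondegenerate and $W^\perp$ is positive definite. If $\e\notin W$, the projection of $\e$ to $W$, normalized, is an invariant vector $y$ with $\langle y,y\rangle=-1$. Then $y_1/\Lambda_k$ is stationary and nonzero, which is impossible.

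In both cases $U+\R\e=U^+ +\R\e$. In the planar case $U=\bar U$.

\begin{proposition}\label{flat}
As $r\to\infty$, $\ r^{-1}\log\big(\w(T_0)/\w(T_0+e^rU)\big)\to0$ in probability.
\end{proposition}
\begin{proof}
We treat each case on its own invariant event. For $k<j$ define bodies in $U$ by
\[
B_{j,k}=|I_k|^{-1/2}(U\cap g_k\B)\quad\text{(I)},\qquad
B_{j,k}=|I_k|^{-1/2}\Big(\frac{\Lambda_k}{\Lambda_j}(W\cap g_j\B)+\B'\Big)\quad\text{(II)}.
\]
Here $\B'$ is the unit ball of the form on $U'=U\cap W^\perp$. Let $P^b_{j,k}$ be $T_j$ thickened by $e^b|I_j|B_{j,k}$. We claim that for every $\eta>0$ there is $A$ such that, for every $b\ge2$,
\begin{equation}\label{claim}
\limsup_{M\to\infty}\frac1M\sum_{k\le M}\PP\big(\w(P^0_{0,-k})>Ab^{A_0}\w(P^b_{0,-k})\big)\le\eta .
\end{equation}
This suffices. We have $P^0_{0,-k-l}\subset P^b_{0,-k}$ with $b$ bounded by a multiple of the length of the chain between $-k-l$ and $-k$. These lengths, divided by $l$, are uniformly integrable. So \eqref{claim} and W2 show that the increments of $\EE\log(\w(T_0)/\w(P^0_{0,-k}))$ over $l$ steps are at most $o(l)$ on average. This expectation is therefore $o(k)$. Finally, $P^0_{0,-k}$ eventually contains $T_0+e^{ck}U$ for some invariant $c>0$.

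\emph{Step 1: geometry.} Let $U^c=U^\perp$ if $\e\in U$, and $U^c=\R\e+(U+\R\e)^\perp$ otherwise. This is an invariant complement of $U$. Let $p_k$ be the $U$-component of $\ell_k$. On affine maps $\R\to U$ let $\|\cdot\|_{j,k}$ be the norm whose unit ball consists of the maps sending $I_j$ into $|I_j|B_{j,k}$.

In Case I put $\zeta=\mathbf t$, $W_0=0$ and $U_\zeta=U$. In Case II put $\zeta=(\mathbf t,\theta)$, $W_0=W\cap\e^\perp$ and $U_\zeta=\R N_\theta+U'$. Let $Y(p)\in U/W_0$ be the class of the slope of $p$. For $y\in U/W_0$, let $E_\zeta y$ be the affine map that vanishes at $\mathbf t$ and has slope in $U_\zeta$ of class $y$. Put $\pi_\zeta=1-E_\zeta Y$, a projection onto $\ker Y$.

Consecutive lines $\ell_i,\ell_{i+1}$ differ in position at time $\mathbf t$ by an element of $e^{o(|i|)}|I_i|^{1/2}g_i\B$, and in velocity by an element of $e^{o(|i|)}|I_i|^{-1/2}g_i\B$. We sum over $-k\le i<0$, using $\Lambda_i/\Lambda_0=(|I_i|/|I_0|)^{\gamma}e^{o(k)}$. In each case this gives, as $k\to\infty$:
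\begin{itemize}
\item[(a)] $\|\pi_\zeta(p_0-p_{-k})\|_{0,-k}\to0$;
\item[(b)] in the same norm, $Y(p_0)$ differs by $o(1)$ from the corresponding component of the limit velocity;
\item[(c)] the $U^c$-components of $\ell_0$ and $\ell_{-k}$ differ by $e^{o(k)}$ in the coordinates of $T_0$.
\end{itemize}
For the velocity in (c) we use that the limit velocity is invariant modulo $U$, or modulo $U^+$. In the remaining direction, which occurs in Case I with $\gamma\le-\frac12$, the caps for $i<0$ are no wider than that of $T_0$, up to $e^{o(k)}$.

Call $(|I_{-k}|,g_{-k})$ in Case I, and $(|I_{-k}|,\Lambda_{-k})$ in Case II, the \emph{shape} at scale $k$. Given $s_0$ it has entropy $o(k)$. Indeed, in Case I the point $\theta_{-k}$ lies within $e^{o(k)}/\Lambda_{-k}$ of $\theta_0$ or of the invariant $\theta$. Here and below, exceptional events contribute $o(k)$ to entropies, by uniform integrability and the exponential bound for balls.

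\emph{Step 2: independence.} Let $\mathcal A$ record the $M^2$-cluster of $s_0$, the interval $I_0$, the $U^c$-component of $\ell_0$ at the resolution of $T_0$, and in Case II the frame $g_0$. For this resolution we use the metric of the form on $(U+\R\e)^\perp$ and the unit $\Lambda_0^{-1}\e$, both scaled by $|I_0|^{1/2}$. The invariants are $\mathcal A$-measurable. By (c),
\begin{equation}\label{small}
\mathbf H(\mathcal A\mid s_i,\ i\le-M)=o(M).
\end{equation}

Choose $J$ independent uniform scales in $[1,M]$, and let $k$ be one of them, chosen at random. For each scale, fix a randomly translated grid whose cells are large multiples of the unit ball of $\|\cdot\|_{0,-k}$. The \emph{window} at that scale is the position of $p_0$ in its cell, in normalized coordinates and to a fixed fine precision. Let $\mathcal F$ be generated by $\mathcal A$, the random choices, the shapes, cells and windows at the chosen scales larger than $k$, and the shape and cell at scale $k$. Let $\nu$ be the law of the window at scale $k$ given $\mathcal F$. We let $M\to\infty$ and then $J\to\infty$. The following statements hold up to errors as small as we please.

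(i) \emph{A variable $Z$ of bounded entropy is independent of the window, given $\mathcal F$.} By the chain rule over the $J$ scales, the mutual information is at most $\mathbf H(Z)/J$.

(ii) \emph{Fix $j<0$, and let $\zeta'$ come from an independent continuation of the chain from $s_j$ towards $-\infty$. Then $(\nu,\zeta')$ and $(\nu,\zeta)$ have the same law, to any fixed precision.} Indeed,
\[
\sum_{i\le0}\mathbf I(s_{i-1};\text{the $J$ shapes}\mid s_i,\dots,s_0)=o(M).
\]
By stationarity, and since a shift by $o(M)$ hardly changes the law of the scales, any bounded part of the chain below $s_0$ is nearly independent of the shapes, given $s_0$. And $\nu$ is determined by $s_0$, the shapes and the random choices.

(iii) \emph{Given $\mathcal F$, $\zeta$, and $\pi_\zeta p_0$ to any fixed precision, $Y(p_0)$ lies within $a$ of any prescribed affine hyperplane with probability at most $\varpi(a)$.} Here $\varpi(a)\to0$ as $a\to0$, uniformly in the precision. By Lemma \ref{zero}, stationarity and (b), this is true given $(s_i)_{i\le-k}$. By \eqref{small} and the chain rule, for most $k$ further conditioning on $\mathcal A$ hardly changes the law of a bounded number of steps above $s_{-k}$. These steps determine $Y(p_0)$ approximately. By (a), and because the grids are random, all the remaining data are determined with high probability by $\mathcal A$ and $(s_i)_{i\le-k}$.

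\emph{Step 3: translation invariance.} Round $Y$ to a mesh $\sigma$, very small in terms of $\eta$ and $b$. Let $D_r(\nu,\zeta)$ be the entropy under $\nu$ of the rounded $Y$, given the cell of $\pi_\zeta p$ in a randomly translated dyadic grid of mesh $2^{-r}$. It is bounded and decreases with $r$.

On $\ker Y$, the unit ball of $\|\cdot\|_{j,-k}$ shrinks to a point as $j\to-\infty$, uniformly in $k$, relative to that of $\|\cdot\|_{0,-k}$. The norms of $E_\zeta$ and $E_{\zeta'}$ with respect to $\|\cdot\|_{j,-k}$ are tight. By pigeonholing over a long but fixed list, choose $r<r'$ and $j$ so that $\EE(D_r-D_{r'})$ is tiny, while with high probability this ball is far smaller than $2^{-r}$ and far larger than $2^{-r'}$. By (ii), $\EE(D_r-D_{r'})$ is also tiny for $\zeta'$.

With high probability $\pi_\zeta p$ and $\pi_{\zeta'}p$ lie in the same cell of mesh $2^{-r}$. Restrict $\nu$ to this cell. Let $\lambda,\lambda'$ be the laws of $\pi_\zeta p$ and $\pi_{\zeta'}p$, smoothed over the unit ball of $\|\cdot\|_{j,-k}$ in $\ker Y$. By Pinsker's inequality, conditioning on a typical rounded value $y$ of $Y$ hardly changes $\lambda$ or $\lambda'$ in total variation. But
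\[
\pi_{\zeta'}p=\pi_\zeta p+(E_\zeta-E_{\zeta'})Y(p).
\]
So $\lambda'$ is close to the translate of $\lambda$ by $(E_\zeta-E_{\zeta'})y$. Taking two independent values $y,y'$, we find that $\lambda$ is nearly invariant under
\[
z=(E_\zeta-E_{\zeta'})(y-y').
\]
The error is $O_\eta(\sigma)$, plus terms as small as we please.

Repeat this $\dim U$ times, with independent $\zeta',y,y'$, to get maps $z_1,z_2,\dots$. The value $z(\mathbf t)$ is $\mathbf t'-\mathbf t$ times the vector of $U_{\zeta'}$ of class $y-y'$. Almost surely $\mathbf t'\ne\mathbf t$. By Lemma \ref{zero}, $U_{\zeta'}$ almost surely does not lie in a given hyperplane of $U$. Combine this with stationarity, (i) and (iii). Outside probability $\eta/4$, the $z_i$ have norm $O_\eta(1)$, and the vectors $z_i(\mathbf t)$ form a basis of $U$ with determinant $\gtrsim_\eta1$ relative to $|I_j|B_{j,-k}$.

\emph{Step 4: the weight.} Apply (i) to a variable $Z$ which records, to sufficient precision and for every $j$ in the list, $\zeta$, all the $\zeta'$, the interval $I_j$, the $U^c$-part of $T_j$, and in Case II the frame $g_j$. Given $\mathcal F$ and $Z$, the body $P^0_{j,-k}$ is a function of the window, up to a dilation of tight size. Consider its translates by $\sum n_iz_i$, with integers $|n_i|\le e^b$. On a part of $I_j$ of relative length $\gtrsim_\eta1$ they have bounded overlap. So by W3 the mean of their weights is $O_\eta(b^{A_0})\w(P^b_{j,-k})$. These translations change $\w(P^b_{j,-k})$ by a factor $O_\eta(1)$. By Step 3 they hardly change the law of the smoothed window. Markov's inequality and stationarity give \eqref{claim}.
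\end{proof}

\section{The planar estimate}\label{pla}
\begin{proposition}\label{planar}
Let $d=2$. For every weight and every solution,
\[
\sum_{T:\,|I|=\Lambda=1}\w(T)|(u,\phi_T)|^2\lesssim R^{1+C\ep}\sum_{T':\,I=[0,R]}\w(T')|(u,\phi_{T'})|^2,
\]
where on the right $|\log\Lambda|\le(\frac12-\ep)\log R$.
\end{proposition}

We first describe the lossless step. Let $K=4^m$ and $|I|=K$. Let $V=V_1\oplus V_2\oplus V_3$ be an orthogonal decomposition, where $V_1=0$ or $V_1=\{x'=0\}$, and assume that the projections have norm at most $m^C$. A \emph{box} is a set of tiles over unit intervals in $I$, in at most $m^C$ frames per interval, with $\|g\|\le m^C$. Their velocities lie in a ball of radius one, and their positions at time $t_I$ in a ball of radius $K^2$. To each tile attach a solution $\psi_T$ which satisfies the bounds of $\phi_T$ up to powers of $m$, and has frequency support within $m^C$ of $v_T$. Let $\chi$ be a smooth cutoff in the $V_3$-component of the velocity, equal to one on a ball of radius $K^{-1/2}$ and adapted to that ball.

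\begin{lemma}\label{prod}
Suppose $\w(T+K^3V_2)\ge K^{-\ep}\w(T)$ for all $T$ in a box. Then, for all $A,\mu>0$ and all solutions $f$,
\[
\sum_T\w_\mu(T)|(\chi(D)f,\psi_T)|^2\lesssim_AK^{1+C\ep}\sum_{T'}\varkappa(T')^{-A}\w_\mu(T')|(f,\phi_{T'})|^2 .
\]
Here $T'$ lies over $I$, in a frame with $0\in\omega$ and $|\log\Lambda|\le(\frac12-\ep)\log K$, and $\Lambda=1$ if $V_1=0$. Its velocity is within $m^C$ of those of the box. The number $\varkappa(T')-1$ is $K^{-2}$ times its spatial distance from the box.
\end{lemma}
The case $V_1\ne0$ relies on Proposition \ref{planar}, whose proof uses only the case $V_1=0$.

\begin{proof}
By a Galilean transformation the velocities are $O(m^C)$ and $\chi$ is centered at zero. Powers of $m$ are absorbed in $K^\ep$. Let $\rho$ cut off to velocities $O(m^C)$. Let $\eta$ cut off the data at time $t_I$ to a large multiple of the ball of positions. Put $f_0=\rho(D)\chi(D)\eta\rho(D)f$. Replacing $\chi(D)f$ by $f_0$ causes a rapidly decaying error, which is acceptable.

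Let $P''\subset V_2$ be a ball of radius $K^{5/2}$ centered at the box, and put $\w'(P')=\w_\mu(P'\times P'')$. By hypothesis, the left side is at most $K^{C\ep}$ times the integral of $|f_0|^2$ over $I\times V$ against the $\w'$-weight of the unit cubes of $\R\times V_1\times V_3$.

Expand $f_0$ in packets $\phi_{T_2}\otimes\phi_{T_3}$ over $I$ in $V_2\oplus V_3$. The coefficients are solutions on $V_1$. Integration over $V_2$ gives the sum over $T_2$ of squares. Only $O(1)$ velocities occur among the $T_3$, so Cauchy--Schwarz separates these too. For each fixed position in $V_3$, apply Proposition \ref{planar} on $V_1$. Then average over that position by W3. If $V_1=0$, average over time and position together by W3. We obtain the asserted bound, without $\varkappa$, in terms of the coefficients of $f_0$. The weights are $\w'(T_1\times T_3)\lesssim\varkappa^C\w_\mu(T')$.

All the cutoffs are smooth at the scale of every $T'$. So the coefficients of $f_0$ are dominated by those of $f$ in the same frame, with rapidly decaying tails and with any power of $\varkappa^{-1}$.
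\end{proof}

\begin{proof}[Proof of Proposition \ref{planar}]
Use the states with $|\log\Lambda|\le(\frac12-\ep)\log|I|$, and put
\[
\E(T)=|I|^{1+\beta}\w(T)|(u,\phi_T)|^2,
\]
where $\beta$ is a large multiple of $\ep$. By Lemma \ref{step} it suffices to prove \eqref{goal}. That lemma also gives M1.

Let $\G$ consist of the $s$ with an admissible $s'$ such that
\begin{equation}\label{jump}
\E(s')\ge e^{C\dd(s,s')}\E(s).
\end{equation}
Jumping to $s'$ gives M2 if $C$ is large. In M3 use the frame $(I_s^{(m)},\omega_s)$. For $s\notin\G$, and $C_1$ large, we have the following principle.

\smallskip
$(*)$ Suppose that the coefficients of a solution $\psi$ in this frame are $O_A(e^{C_Am-A\dd(s,\cdot)})$ for all $A$, are supported on admissible states, and vanish on $\N_m(s)$. Then $|(u,\psi)|\le\frac1{10}|(u,\phi_{T_s})|$.
\smallskip

Indeed, states within distance $C_1m$ and outside $\N_m(s)$ have small energy, and for the others we use the failure of \eqref{jump}. We now verify M4, with $K=4^m$. Compatibility always includes the requirement that the level be at most $N-3m$. There are two kinds of data.

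\emph{Interval data.} The datum is an interval $J$, and $s$ is compatible if $I_s=J$. For one $J$, Lemma \ref{step} gives a transport of price $K^{C\ep-\beta}$, with a factor $e^{\delta\dd}$ to spare. Sources within distance $Cm/\delta$ of a given target belong to $O(m^3)$ clusters, hence use $O(m^3)$ intervals. For the other sources the spare factor pays for all $K$ intervals.

\emph{Subspace data.} The datum is an affine subspace $v+U$. We use the coordinates of $s$. Compatibility requires that the velocities of $\N_{3m}(s)$ lie within $K^{-1}$ of $v+U$. It also requires either that $U$ be a null line, or that $V=U\oplus U^\perp$, with projections of norm at most $m$, and $\w(T+K^3U)\ge K^{-\ep}\w(T)$.

In the second case $(*)$ lets us replace $u$ by $\chi(D)u$, and we use Lemma \ref{prod} with $V_1=0$, $V_2=U$. In the first case we cut off to the $K^{\ep-1}$-neighborhood of $v+U$ instead, and take the frame of boost $K^{\pm(1/2-\ep)}$ whose tiles are long in the direction $U$. Only $K^{C\ep}$ velocities of this frame occur for each box. Cauchy--Schwarz and W3 then give the conclusion of Lemma \ref{prod} directly. Divide the compatible states into boxes, and send each box to the $T'$ in proportion to the terms on the right. The price is $K^{C\ep-\beta}$. This proves M4.

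Suppose that \eqref{goal} fails. If $\mathbf t$ is an invariant, $s_0$ is compatible with one of the two intervals of its length whose closure contains $\mathbf t$. Otherwise, by Lemma \ref{conf} and Proposition \ref{flat}, a default state is compatible with $\bar{\mathbf v}+\bar U$, outside probability $o(1)$ as $m\to\infty$. Note that a nonzero nondegenerate subspace is not contained in $\e^\perp$. By Lemma \ref{excl}, default states have probability zero, a contradiction.
\end{proof}

\section{Pruned wave packets}\label{pru}
From now on $d\ge3$ and $\w$ is as in Theorem \ref{weighted}. Choose $q$ large in terms of $\delta$, and then $L$ large. Put
\[
h_\tau(T)=\min\big(1,\Lambda^{-\ep}\w(T)/\tau\big)^q,\qquad H_F^\tau f=\sum_{T\text{ in }F}h_\tau(T)(f,\phi_T)\phi_T .
\]
Then $0\le H^\tau_F\le1$. Writing $H_i=H^\tau_{F^{(i)}}$, define the \emph{pruned wave}
\[
u_F^\tau=(1-H_1)(1-H_2)\cdots u .
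\]
The product converges by the decay of $\w$. For a state $s=(T,\tau)$ in $F$ put
\[
c_s=(u_F^\tau,\phi_T),\qquad\E(s)=|I|^{1+\beta}\tau\Lambda^{-\ep}h_\tau(T)|c_s|^2,
\]
where $\beta$ is a large multiple of $\ep$. Passing from $F$ to $F^{(i)}$ gains a factor $L^{-\ep i}$ in price. If $u_i=u^\tau_{F^{(i)}}$, and primes denote a second pruning, then
\begin{equation}\label{tel}
u_0=u_j-\sum_{i=1}^jH_iu_i,\qquad u_0-u_0'=\sum_{i\ge1}(1-H_1)\cdots(1-H_{i-1})(H_i'-H_i)u_i' .
\end{equation}
Each $H_i$ moves velocities in $\bar V$ by $O(1)$ in the norm $\|\cdot\|_s$. So terms of depth $i$ move them by $O(i)$, and the transports below satisfy the third condition of admissibility.

\subsection{A Bessel inequality}
Fix $I$, $\tau$ and a boost $\Lambda_0$, and put $\mu=\tau\Lambda_0^\ep$. A \emph{path} of depth $i$ is a sequence of tiles $T_0,\dots,T_i$, where $T_k$ is in $F^{(k)}$ and $F$ is any frame over $I$ of boost $\Lambda_0$. Put $\lambda=L^i$. In the coordinates of $F$, split the difference of the lines of $T_{k-1}$ and $T_k$ as $(p_1,p',p_2)$. Each part includes position and velocity. Call $L^{k-1}|p_1|+|p'|+L^{-k}|p_2|$ the \emph{jump}. Uniformly in $L$,
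\[
|(\phi_{T_{k-1}},\phi_{T_k})|\le C_AL^{-1}(1+\text{jump})^{-A}.
\]
The size of a path is the product of these inner products, in absolute value. An intermediate tile is located in $p_1$ by its successor, and in $p_2$ by its predecessor. So the paths between two given tiles have total size at most $C^i\lambda^{-1}\le\lambda^{\delta-1}$.

A path is \emph{alive} if $\w(T_k)\le\mu L^{-\ep k}$ for $1\le k\le i$. Only such paths survive multiplication by the factors $1-h_\tau(T_k)$. It is \emph{tame} if all jumps are at most $\lambda^\delta$ and $\w(T_0)\ge\mu\lambda^{-\delta}$. The other paths, with the factor $h_\tau(T_0)^{1/4}$, form a matrix with row and column sums $O(\lambda^{-100d})$. For paths with a large jump, the exponent may be any number fixed before $L$.

\begin{lemma}\label{count}
Consider tame alive paths of depth $i$.
\begin{itemize}
\item[(a)] For $k\le i$, the paths through a given $T_k$ have $O(\lambda^{\ep/20}L^k\w(T_k)/\mu)$ initial tiles.
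\item[(b)] Fix $T_0$ and $\tau_i\le\tau$. Consider the tiles $\tilde T_0$ with $|\tilde\theta-\theta|\ge L^{i-1}/\Lambda_0$ such that $T_0$ and $\tilde T_0$ have paths to a common $T_i$ with $\w(T_i)\le\mu\lambda^{-\ep}\tau_i/\tau$. The number of pairs $(\tilde T_0,T_i)$ is $O(\lambda^{2+\ep/15}\tau_i/\tau)$.
\end{itemize}
\end{lemma}
\begin{proof}
We use C\'ordoba's argument \cite{Co}. The $\kappa$-neighborhoods of the graphs of two affine functions at distance $\rho$, over a unit cube, meet in measure $O(\kappa^2/(\kappa+\rho))$. Suppose that a ball of radius $\rho_0$ contains $\Delta_0\rho_0/\kappa$ functions of a family, and each smaller ball of radius $\rho\ge\kappa$ contains at most $\Delta\rho/\kappa$. By Cauchy--Schwarz, the neighborhoods fill a fraction
\begin{equation}\label{cord}
\gtrsim\Delta_0/\big(\Delta\log(2\rho_0/\kappa)\big)
\end{equation}
of a slab of thickness $\rho_0$.

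(a) Let $\Delta\ge1$ be the maximum, over $k$ and $T_k$, of $L^{-k}$ times the number in question. In the coordinates of $T_k$, each $\lambda^{C\delta}T_0$ contains a slab of thickness $L^{-k}$ over a unit cube. The slab lies in $\lambda^{C\delta}T_k$ and surrounds the hyperplane $\langle N_\theta,x-\ell_{T_0}(t)\rangle=0$, viewed as a graph in $x_2$. Hyperplanes in a ball of radius $L^{k'-k}$ have paths through only $\lambda^{C\delta}$ tiles $T_{k'}$. Indeed, the ball fixes the frame and the coordinate $p_2$ of $T_{k'}$, and $T_k$ fixes $p_1$ and $p'$. By \eqref{cord} and W3,
\[
\w(T_k)\gtrsim\lambda^{-C\delta}\mu\,L^{-k}\#\{T_0\}/\Delta .
\]
At the maximum this gives $L^{\ep k}\lesssim\lambda^{C\delta}$, since the paths are alive. So $\Delta\lesssim\lambda^{C\delta}L^{Ck}\lesssim\lambda^{C\delta/\ep}$, and (a) follows.

(b) Use coordinates of the scale of $T_i$ in which $\theta=0$ and $\ell_{T_0}=0$. Then $|\tilde\theta|\sim_L1$. So $\langle N_{\tilde\theta},N_0\rangle=-|\tilde\theta|^2/2$ is bounded away from zero, and the hyperplane of $\tilde T_0$ is a graph
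\[
x_1=p_1(t)+2|\tilde\theta|^{-2}(x_2+\tilde\theta\cdot x').
\]
It determines $\tilde T_0$ up to $\lambda^{C\delta}$ choices, at resolution $\lambda^{-1}$. The affine function $p_1$ has size $O(\lambda^{1+C\delta})$ and determines $T_i$ up to $\lambda^{C\delta}$ choices. By (a), a ball of radius $\rho\le1$ contains $O(\lambda^{\ep/20+C\delta}\rho\lambda)$ of these graphs. Take a ball of radius $\rho\ge1$ for which the ratio $\Delta^*$ of the number of graphs to $\rho\lambda$ is maximal. Its slab, over $|t|,|x'|,|x_2|\le1$, contains some $T_i$ after dilation by $\lambda^{C\delta}$. By \eqref{cord} and W3,
\[
\lambda^{-C\delta}\min(1,\Delta^*\lambda^{-\ep/20})\lesssim\lambda^{-\ep}\tau_i/\tau .
\]
Hence $\Delta^*\lesssim\lambda^{\ep/20}\tau_i/\tau$, which gives (b).
\end{proof}

Let $c$ be a sequence on all tiles over $I$ of boost $\Lambda_0$. Let $\mathcal D$ expand each packet in the parent frame, and add the results over sibling frames. Put $c^{(0)}=h_\tau^{1/4}c$ and $c^{(i)}=(1-h_{\tau_i})\mathcal Dc^{(i-1)}$, where $\tau_i\le\tau$. For $\tau_i=\tau$ this is the adjoint of pruning.

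\begin{lemma}\label{bessel}
We have $\|\mathcal Dc^{(i-1)}\|^2\lesssim L^{\ep i/5}\|c\|^2$.
\end{lemma}
\begin{proof}
Color the cubes of each size with $2^{d-2}$ colors, so that cubes of one color do not touch. At a cost $C^i\le L^{\delta i}$, assume that the frames in the support of $c$ have the same color at each depth up to $i$. Expand $\|c^{(i)}\|^2$ over pairs of sibling frames. The diagonal terms sum to at most $\|c^{(i-1)}\|^2$. For the others, take absolute values along paths, and use Schur's test and Lemma \ref{count}(b). This gives
\begin{equation}\label{cross}
\|c^{(i)}\|^2\le\|c^{(i-1)}\|^2+C\big(L^{\ep i/10}\tau_i/\tau+L^{-10i}\big)\|c\|^2 .
\end{equation}
Sum this inequality, and note that $\|\mathcal D\|\lesssim1$.
\end{proof}

The proof shows that \eqref{cross} remains valid for $i>j$ if $c^{(j)}$ is formed from only some of the paths of depth $j$.

\subsection{Basic moves}
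\begin{lemma}\label{basic}
For a fixed interval $J$ and $K=4^m$, the energy of the states over $J$ can be transported to the states over $J^{(m)}$ at price $O(K^{C\ep-\beta})$, with a factor $e^{\delta\dd}$ to spare. The energy of the states with $h_\tau(T)\le c_0$ can be transported within each interval at a price which tends to zero with $c_0$.
\end{lemma}
\begin{proof}
Use the second identity in \eqref{tel}, with $F'=(J^{(m)},\omega)$ and $\tau'=\tau/K$. By Lemma \ref{step}, $h_\tau(T)\lesssim\sigma^qh_{\tau'}(T')$. So for any solution $f$, the masses $h_\tau(T)|(f,\phi_T)|^2$ of a frame over $J$ are transported to $h_{\tau'}(T')|(f,\phi_{T'})|^2$ at price $O(K^\ep)$. As $|J|\tau=|J^{(m)}|\tau'$, this handles $u_0'$.

The term of depth $i$ is a matrix applied to the sequences $h_{\tau'}^{1/2}(u_i',\phi_{T'})$ and $h_\tau^{1/2}(u_i',\phi_T)$. By Lemma \ref{bessel}, the square of its norm is $O(L^{\ep i/5})$. Apply Lemma \ref{hall} with $\varrho=e^\dd$, $X=(KL^i)^C$ and $\alpha=2\delta$. For the second sequence, follow this by the transport above. The total price is $O(K^{C\ep-\beta}L^{-\ep i/2})$, and we sum over $i$ by Cauchy--Schwarz.

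For the second assertion take $F'=F$ and $\tau'\sim\Lambda^{-\ep}\w(T)$. Lowering the threshold costs $h_\tau^{-2/q}$ at most, while Lemma \ref{bessel} leaves a factor $h_\tau^{1/2}$ unused.
\end{proof}

Taking $m=m_0$ large gives M1. A transport which stays in one interval will always be followed by M1, which makes it admissible.

Now let $h_\tau(T)>c_0$, $j=\kappa m$ and $\lambda=L^j$, where $\kappa$ is a large integer. For $s=(T,\tau)$ in $F=(J,\omega)$ put
\[
u^*=u^\tau_{(J^{(m)},\omega^{(j)})},\qquad\psi=(1-H_j)\cdots(1-H_1)\phi_T .
\]
Thus $c_s=(u_j,\psi)$. Measure the velocity coordinate $v_1$ in the units of $F^{(j)}$. Choose for each $s$ an interval $\Sigma_s$ of length $\lambda^\delta$. Expand $\psi$ as a sum over alive paths. Let $\psi^\sharp$ be the part which comes from tame paths whose last tile has $v_1\notin\Sigma_s$.

\begin{lemma}\label{narrow}
The energy obtained by replacing $c_s$ with $c_s-(u^*,\psi^\sharp)$ can be transported to $\E$ at price $O(\lambda^{-\ep/4})$.
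\end{lemma}
\begin{proof}
Write the difference as $(u_j-u^*,\psi^\sharp)+(u_j,\psi-\psi^\sharp)$. Paths with a large jump are negligible, by Cauchy--Schwarz. Split the rest of $\psi-\psi^\sharp$ into pieces $\psi^{\tau'}$, according to the dyadic size $\tau'$ of $\Lambda^{-\ep}\w$ at the last tile. By W2, $\lambda^{-2}\tau\le\tau'\le\tau$.

The matrix of $\psi^{\tau'}$ has entries at most $\lambda^{\delta-1}$. Since $v_1\in\Sigma_s$, each $T$ is joined to at most $\lambda^{1+C\delta}$ last tiles. Lemma \ref{count}(a) bounds the number of $T$ for each last tile. By Schur's test the square of the norm is $O(\lambda^{\ep/10}\tau'/\tau)$. This pays for lowering the threshold, so the terms $(u^{\tau'}_{F^{(j)}},\psi^{\tau'})$ have price $O(\lambda^{-\ep/2})$.

The remainder of $u_j$ is the sum of $u^{2\sigma}_{F^{(j)}}-u^\sigma_{F^{(j)}}$ over dyadic $\sigma\in[\tau',\tau)$. Use \eqref{tel}, and \eqref{cross} with $\tau_i=2\sigma$ for $i>j$. At total depth $i$ the square of the norm is $O(L^{\ep i/5}\sigma/\tau)$. The targets have threshold $\sigma$, so the price is $O(L^{-\ep i/2})$.

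Finally, by these bounds and \eqref{cross}, Lemma \ref{bessel} remains valid when $\psi$ is replaced by $\psi^\sharp$. Apply \eqref{tel} to $u_j-u^*$, and argue as in Lemma \ref{basic} with the threshold unchanged. The price is $O(e^{Cqm}\lambda^{-\ep/2})$, which suffices for large $\kappa$.
\end{proof}

Let $\G$ consist of the states satisfying \eqref{jump}, those with $h_\tau\le c_0$, and those with $|(u^*,\psi^\sharp)|\le\frac12|c_s|$ for some $m\ge m_1$ and some $\Sigma_s$. For $c_0$ small and $m_1$ large, we have proved M2. In M3 we use the frame $(J^{(m)},\omega^{(\kappa m)})$. The principle $(*)$ holds as before, with $u^*$ in place of $u$ and with $c_s$ on the right.

Let $s\notin\G$, $m\ge m_1$ and $\lambda=L^{\kappa m}$. Since $\Sigma_s$ is arbitrary, $(*)$ shows that
\begin{equation}\label{spread}
\text{the coordinates $v_1$ of $\N_m(s)$ have diameter $\gtrsim\lambda^\delta$, in the units of $F^{(\kappa m)}$.}
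\end{equation}
Also there is a tame alive path from $T$, whose last tile lies in $\lambda^{C\delta}(T+\lambda\R\e)$. As $\w(T)\gtrsim\mu$, it follows that
\begin{equation}\label{ess}
\w(T+\lambda\R\e)\lesssim\lambda^{-\ep/2}\w(T).
\end{equation}

\section{Going from chains to the weighted estimate}\label{fin}
\subsection{The lossless moves}
We verify M4. Let $K=4^m$. Interval data are handled as in Section \ref{pla}, using Lemma \ref{basic}. A datum of the second kind consists of a point $\vartheta\in\R^{d-2}$, an orthogonal decomposition $V=V_1\oplus V_2\oplus V_3$ with $V_1=\R N_\vartheta+\R\e$, and a coset $v+V_1+V_2$. A state $s=(T,\tau)\notin\G$ in $F=(J,\omega)$, of level at most $N-3m$, is compatible if:
\begin{itemize}
\item $\Lambda|\theta-\vartheta|\le m$;
\item $\w(T+K^3V_2)\ge K^{-\ep}\w(T)$;
\item the velocities of $\N_{3m}(s)$ lie within $K^{-1}$ of the coset, in the coordinates of $F$.
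\end{itemize}
Assign one datum to each cluster. Let $j=3\kappa m$, and let $u^*$ be the pruned wave belonging to $\N_{3m}(s)$.

\emph{Step 1: changing the deep part of the pruning.} Consider two pruned waves attached to a compatible state. Suppose that their cubes equal or adjoin $\omega^{(j)}$, their intervals lie between $J$ and $J^{(3m)}$, and their thresholds are within a factor $K^C$ of $\tau$. Test their difference against packets within distance $Cm$ of compatible states. We claim that the resulting energy can be transported at price $K^{-1}$, even after multiplication by $K^C$, if $\kappa$ and then $C_1$ are large.

Use the second identity in \eqref{tel}. A term of total depth $i>j$ gains $L^{-\ep i}$. Comparing the two prunings by \eqref{ad} costs $K^{Cq}$. By Lemma \ref{hall}, it suffices to bound the square of the norm of the test matrix by $K^CL^{\ep i/2}$. Let $j_2=C'qj/\ep$, with $C'$ large.

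Suppose $i\le j_2$. For each target frame, a cluster contributes only $K^C$ test frames, because its compatible states have $\theta$ close to $\vartheta$. Only $O(m^3)$ clusters are within distance $Cj_2\log L$ of a target, and the others are negligible by Schur's test. This gives the bound $K^C$.

Suppose $i>j_2$. Expand the test packets at depth $j$, where $h\gtrsim L^{-Cqj}$ apart from rapidly decaying tails. Lemma \ref{bessel} gives $K^CL^{Cqj+\ep i/5}$. This proves the claim.

\emph{Step 2: removing the near part.} Let $j_0$ be a large multiple of $\ep^{-1}\log m$, and put $\psi_T=(1-H_{j_0})\cdots(1-H_1)\phi_T$. By \eqref{tel},
\[
c_s=(u^*,\psi_T)+(u_j-u^*,\psi_T)-\sum_{j_0<i\le j}(H_iu_i,\psi_T).
\]
Step 1 handles the second term. In the last sum, a cluster contributes $O(m^{d-2})$ frames over each interval. So the term of depth $i$ has price $O(m^CL^{-\ep i/2})$, with $C$ independent of $j_0$, and the total is at most $m^{-10}$. By $(*)$ we may replace $u^*$ in the first term by $\chi(D)u^*$, where $\chi$ cuts off to the $K^{-1/2}$-neighborhood of the coset.

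\emph{Step 3: the main term.} Rescale by $|J|$ and $g_{\vartheta,\Lambda}$, divide the compatible states into boxes, and put $\mu=\tau\Lambda^\ep$. We have $\tau h_\tau(T)\le\Lambda^{-\ep}\w_\mu(T)$. Lemma \ref{prod} transports the main term, at price $K^{C\ep-\beta}$, to the masses
\begin{equation}\label{out}
|J^{(m)}|^{1+\beta}(\Lambda')^{-2\ep}\varkappa(T')^{-A}\w_\mu(T')|(u^*,\phi_{T'})|^2 .
\end{equation}
Here $T'$ lies in a frame $(J^{(m)},\omega')$ with $\vartheta\in\omega'$, of boost $\Lambda'\le K^{1/2-\ep}\Lambda$. If $\varkappa\ge K$, expand $\phi_{T'}$ in the frame of $u^*$ by \eqref{ad}. The coefficients of $u^*$ there are those of states, and the price is negligible for large $A$.

For the other $T'$ choose a dyadic $\tau'$ with $\tau'\le(\Lambda')^{-\ep}\w_\mu(T')<2\tau'$. By Step 1 we may replace $u^*$ by $u^{\tau'}_{(J^{(m)},\omega'')}$, where $\omega''$ is the ancestor of $\omega'$ of the size of $\omega^{(j)}$. The first identity in \eqref{tel} expresses this wave through $u^{\tau'}_{(J^{(m)},\omega')}$ and $O(m)$ terms $H_i'u_i'$. Each cluster uses only $O(m)$ cubes $\omega'$, and each $T'$ is used by at most $m^C$ boxes. By Lemma \ref{hall}, the masses \eqref{out} are transported to $\E$ at price $O(m^C)$.

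These transports are admissible. Indeed $\Lambda'\le K^{1/2-\ep}\Lambda$, and a term of depth $i$ in Step 3 moves the velocity by $O(m^C+i)$. This proves M4.

\subsection{Proof of Theorem \ref{weighted}}
First we prove \eqref{goal}. If it fails, consider the stationary chain. By Lemma \ref{excl} and the interval data, default states have probability zero on the event that $\mathbf t$ is an invariant.

Suppose $U^+\subset\e^\perp=\{v_1=0\}$. By Lemma \ref{conf}, with probability tending to one the coordinates $v_1$ of $\N_m(s_0)$, for a default state $s_0$, have diameter $O(1)$ in the units of \eqref{spread}. This is impossible. So Proposition \ref{flat} applies to almost every default state, and \eqref{ess} shows that $\e\notin U$.

Hence $V_2=U\cap\e^\perp$ is positive definite. The plane $V_1=U^+\cap V_2^\perp$ is nondegenerate and contains $\e$, so it equals $\R N_\vartheta+\R\e$ for an invariant $\vartheta$. The number $\Lambda_0|\theta_0-\vartheta|$ is finite. By Proposition \ref{flat} and Lemma \ref{conf}, default states are compatible with this decomposition and the coset $\bar{\mathbf v}+U^+$, outside probability $o(1)$. Lemma \ref{excl} now shows that default states have probability zero. This contradiction proves \eqref{goal}.

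The left side of the theorem is bounded by $\sum\w(T)|(u,\phi_T)|^2$, summed over the frames $(J,\omega_0)$ with $|J|=1$ and $\omega_0$ the unit cube. Sort these tiles by the dyadic size $\tau$ of $\w(T)$, and use the first identity in \eqref{tel} with $j=\infty$. This bounds the sum by the energy at level zero.

It remains to estimate $\E_{\rm top}$. We may assume $w\le1$. At the cost of a power of $\log R$, we may also assume that $u(t_0)$ is supported where $w+R^{-1}\sim\mu_0$. If this support meets $rT$, then $\w(T)\lesssim r\mu_0$. So, by the decay of the packets, every terminal frame satisfies
\begin{equation}\label{top}
\sum_T\w(T)^q|(u,\phi_T)|^2\lesssim\mu_0^q\|u(t_0)\|_2^2 .
\end{equation}
For $d=2$, this bound with $q=1$ and Proposition \ref{planar} prove the theorem.

For $d\ge3$, put $X_\tau=R^4\max(1,\tau^{-4})$. We have $\w(T)\lesssim R^2/\|g\|$, and there are $O(X^C)$ terminal frames with $\|g\|\le X$. So the frames with $\|g\|>X_\tau$ contribute $O(R^{-10}\|u(t_0)\|_2^2)$ in total. The others lie below $O(1)$ cubes of side about $X_\tau$. By Lemma \ref{bessel}, their contribution at threshold $\tau$ is $O(R^{1+\beta}\tau X_\tau^{C\ep}\|u(t_0)\|_2^2)$. We use this for $\tau\le R^{C\ep}\mu_0$. For larger $\tau$ use $\|u_F^\tau-u\|_2\le\sum_i\|H_iu\|_2$. By \eqref{top} and the decay of $\w$, these thresholds are negligible, since $q$ is large. Altogether
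\[
\E_{\rm top}\lesssim R^{1+C\ep}\mu_0\|u(t_0)\|_2^2 .
\]
As $\ep$ is arbitrary, Theorem \ref{weighted} follows, and with it Theorem \ref{main}. \qed

\end{document}
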